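# Instability of the Klein–Gordon vacuum on two-dimensional tori via the non-relativistic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zero solution of the cubic Klein–Gordon equation, and of the sine-Gordon equation, on a flat two-dimensional torus is Lyapunov unstable in $H^s\times H^{s-1}$ for every $s>2$. The torus and the positive mass are arbitrary, so the result includes the non-resonant masses for which almost global existence is known. Data of size $\varepsilon$ can be amplified by any prescribed factor within time $O(\varepsilon^{-4s-7})$. The proof regards modes of large transverse frequency as heavy Klein–Gordon fields on a circle and passes to their non-relativistic limit. The Schrödinger dispersion relation supplies approximate resonances, which we make exact by adjusting the amplitudes of a low-frequency background.

**Contents.** 1. Introduction. 2. Development of the normal form. 3. The frequencies. 4. Dynamics at the laboratory scale. 5. Uniform estimates. A. Index of notation. B. Why not just use exact resonances?

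## 1. Introduction

This paper concerns small, smooth, real solutions of
$$\partial_t^2u-\Delta u+m^2u+f(u)=0,\qquad (t,x)\in\mathbb R\times\mathbb T,\qquad m>0,\tag{1.1}$$
where $\mathbb T$ is a flat two-dimensional torus. We assume that $f\in C^\infty(\mathbb R;\mathbb R)$ is odd, that each of its derivatives grows at most polynomially, and that
$$f'(0)=0,\qquad f'''(0)\neq0.$$
The main examples are $f(u)=\pm u^3$ and $f(u)=m^2(\sin u-u)$. Write $\|u[t]\|_s$ for the norm of $(u(t),\partial_tu(t))$ in $H^s\times H^{s-1}$.

If $\|u[0]\|_1$ is small, conservation of energy keeps it small forever. Whether the same is true of the higher norms is a form of Bourgain's question on the transfer of energy to high frequencies [B00]. For typical $m$ and $\mathbb T$, no exact resonance of any order changes a Sobolev norm, and solutions with sufficiently regular data are known to remain small for any polynomial length of time. We show that stability nevertheless fails, for every $m$ and $\mathbb T$.

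The proof has two ingredients:

- the two-scale description of the non-relativistic limit due to Hassell–Jia–Sussman–Vasy [HJSV25], in which a conjugation and a parabolic rescaling isolate a Schrödinger model, while the remaining frequencies are handled by estimates uniform in the speed of light;
- a tuning of the approximate resonances of that model by nonlinear frequency shifts.

Our main result is the following.

**Theorem 1.1.** *Let $\mathbb T,m,f$ be as above, and let $s>2$ and $K>1$. There exists $C>0$ with the following property. For every $\varepsilon\in(0,1]$ there are a global smooth solution $u$ of (1.1) and a time*
$$0<T\le C\varepsilon^{-4s-7}$$
*such that*
$$\|u[0]\|_s\le\varepsilon,\qquad \|u[T]\|_s\ge K\varepsilon .$$

**Corollary 1.2.** *For every $m>0$ and $s>2$:*

1. *For all $\varepsilon,K_0>0$, some smooth solution satisfies $\|u[0]\|_s\le\varepsilon$ and $\sup_t\|u[t]\|_s\ge K_0$.*
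2. *Suppose that, for all small $\varepsilon$, all smooth solutions with $\|u[0]\|_s\le\varepsilon$ satisfy $\|u[t]\|_s=O(\varepsilon)$ for $|t|\le\varepsilon^{-r}$. Then $r\le4s+7$.*

For (1), we may assume $\varepsilon\le 1$ and take $K>K_0/\varepsilon$. For (2), take $K$ larger than the implied constant and let $\varepsilon\to0$. Part (2) says that almost global stability cannot hold in any fixed Sobolev space with $s>2$: the regularity must grow at least linearly with the exponent $r$.

**Remark 1.3.** Every flat torus of dimension $d\ge3$ has a two-dimensional flat quotient, so the theorem carries over by pullback. It cannot extend to $d=1$ for this class of nonlinearities, because the sine-Gordon equation on a circle has conservation laws controlling the higher norms of small solutions.

**Remark 1.4.** The growth is arbitrarily large but finite, and we do not construct an unbounded orbit. The cases $m=0$ and $1<s\le2$ are not covered. We do not claim that the exponent $4s+7$ is optimal.

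**Remark 1.5.** The closest earlier work is as follows.

- Almost global stability for almost every mass was proved on an interval by Bambusi [Bam03]; see also [BG06]. On tori and general compact manifolds, Bernier–Faou–Grébert [BFG20] and Bambusi–Bernier–Grébert–Imekraz [BBGI25] control a lower Sobolev norm up to time $\varepsilon^{-r}$. The latter paper leaves open the behavior of the top norm and the existence of forward cascades.
- For the cubic Schrödinger equation on the square torus, the analogue of Corollary 1.2(1) is the theorem of Colliander–Keel–Staffilani–Takaoka–Tao [CKSTT10], quantified in [GK15]. Variants for problems very close to resonant ones appear in [Gu14, GG22]. Chen has constructed infinite cascades for that equation and for the half-wave equation [Ch26a, Ch26b].
- For second-order wave equations, Bourgain [B96] obtained growth for a spectrally modified equation. Kehle–Moschidis [KM26] proved norm inflation for a quasilinear equation on Schwarzschild–AdS and on perturbed hemispheres, for Baire-generic parameters. They explain that their method does not reach pure power nonlinearities.
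- Low modes drive the growth of high ones in the quasilinear results [MM24, LMMT26]. Our separate, low-regularity estimate for the unexcited modes is in the spirit of [MM24].

We also borrow two familiar devices. Using amplitudes as parameters for frequencies is standard in KAM theory; see [Pö96]. The couplings in §4 are those of the perfect state transfer chain of [CDEL04]. From [HJSV25] we take the strategy, but none of its calculi or theorems.

### 1.1. The non-relativistic limit inside a fixed torus

Consider solutions whose frequencies have the form $\xi=(j,Nk)$, with $k\in\mathbb Z$ and $N$ large. We call $k$ the *sector* of $\xi$. On sector $k$, the linear part of (1.1) is
$$\partial_t^2-\partial_{x_1}^2+m^2+N^2k^2 .$$
Put $N=c^2$ and $X=cx_1$, and divide by $c^2$. The result is
$$c^{-2}\partial_t^2-\partial_X^2+c^2k^2+m^2c^{-2}.$$
Thus each sector $k\neq0$ is a Klein–Gordon field of mass approximately $|k|$, with speed of light $c\to\infty$. Sector $0$ is a one-dimensional nonlinear field, which enters the other sectors as a time-dependent coefficient.

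As in [HJSV25], there are two scales. In a window of $j$'s of width $N^{1/2}$, the *laboratory scale*, the dispersion relation becomes that of the Schrödinger equation after a conjugation. On the *natural scale* $j\sim N$ it remains relativistic. The growth takes place at the laboratory scale. At the natural scale we use only the shape of the free mass shell and an approximately conserved quantity.

### 1.2. Tuning

We excite three families of modes:

- *background* modes $\zeta_1,\dots,\zeta_n$ in sector $0$, which do not depend on $N$;
- *pumps* $\eta_1,\dots,\eta_n$ in sector $1$;
- a *carrier*, which moves through modes $\xi_0,\dots,\xi_n$ in sectors $4,\dots,n+4$.

The $i$th step of the carrier is the interaction $\xi_{i-1}+\eta_i\to\xi_i+\zeta_i$. In the Schrödinger limit, the two incoming waves lose the kinetic energy of their relative motion. Their velocities can be chosen on a grid of mesh $N^{-1/2}$, so this loss can be matched with the energy of $\zeta_i$ up to $O(N^{-1/2})$.

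That error is far larger than the rate of the interaction. However, a background of amplitude $\delta$ shifts its own frequencies by amounts of order $\delta^2$. If $\delta^2\gg N^{-1/2}$, the $n$ background amplitudes can be adjusted to cancel the $n$ errors exactly.

### 1.3. Outline of the paper

- In §2 we construct a normal form in the energy space. It does not depend on $N$.
- In §3 we choose the modes, determine which interactions survive, and carry out the tuning.
- In §4 we solve the limiting system.
- In §5 we prove estimates uniform in $N$ and deduce Theorem 1.1.

Appendix A lists notation. Appendix B, which is not needed for the proof, explains some of our choices.

## 2. Development of the normal form

### 2.1. Fourier coordinates

Let $L^*$ be the lattice of frequencies of $\mathbb T$. After a rotation, a dilation of $(t,x)$ and a rescaling of $u$, we may assume
$$L^*=\mathbb Z(1,0)+\mathbb Z(p_1,p_2),\quad p_2>0,\qquad \kappa:=f'''(0)/6\in\{-1,1\}.$$
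Since $K$ is arbitrary, we may also replace $\|\cdot\|_s$ by any equivalent norm.

Give $\mathbb T$ total measure one, and set
$$\omega_\xi=(|\xi|^2+m^2)^{1/2},\qquad a_\xi=\tfrac12\big(\hat u_\xi+i\omega_\xi^{-1}\partial_t\hat u_\xi\big),\qquad \|a\|_s^2=\sum_{\xi\in L^*}\omega_\xi^{2s}|a_\xi|^2 .$$
Then $u=\sum_\xi(a_\xi e^{i\xi\cdot x}+\bar a_\xi e^{-i\xi\cdot x})$, and $\|a\|_s$ is equivalent to $\|u[t]\|_s$. Let $\mathfrak h^s$ be the corresponding sequence space.

For a real function $G$ on $\mathfrak h^1$, define
$$X_G(a)_\xi=-\frac{i}{2\omega_\xi}\frac{\partial G}{\partial\bar a_\xi},\qquad \{G,G'\}=dG(X_{G'}).$$
Equivalently, $dG=\varpi(X_G,\cdot)$ for the symplectic form $\varpi(a,a')=4\sum\omega_\xi\operatorname{Im}(\bar a_\xi a'_\xi)$. In particular, $\|X_G\|_0$ is comparable to the norm of $dG$ in $(\mathfrak h^1)^*$. Equation (1.1) reads $\dot a=X_H(a)$, where
$$H=H_2+\int_{\mathbb T}F(u),\qquad H_2=2\sum_\xi\omega_\xi^2|a_\xi|^2,\qquad F(u)=\int_0^uf .$$

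We use the following standard consequences of the embeddings $H^1(\mathbb T)\subset L^p(\mathbb T)$, $p<\infty$. Data small in $\mathfrak h^1$ give global solutions with $\|a(t)\|_1\le2\|a(0)\|_1$. Smooth data give smooth solutions. By translation invariance, data supported in a sublattice of $L^*$ remain supported there.

### 2.2. Polynomials with bounded coefficients

Write $a^+=a$ and $a^-=\bar a$. For even $d\ge4$, let $\mathcal P_d$ be the space of real-valued functions
$$Q(a)=\sum_{\sigma_1\xi_1+\dots+\sigma_d\xi_d=0}Q^{\sigma_1\dots\sigma_d}_{\xi_1\dots\xi_d}\,a^{\sigma_1}_{\xi_1}\cdots a^{\sigma_d}_{\xi_d}$$
with bounded coefficients. We call the pairs $(\sigma_l,\xi_l)$ the *legs* of a monomial, and $\Omega=\sum_l\sigma_l\omega_{\xi_l}$ its *detuning*.

**Lemma 2.1.** *If $Q\in\mathcal P_d$, then $X_Q$ is a continuous polynomial map on $\mathfrak h^{s'}$ for every $s'\ge1$, and*
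$$\|X_Q(a)\|_{s'}\le C_{Q,s'}\|a\|_1^{d-2}\|a\|_{s'} .\tag{2.1}$$
*If also $Q'\in\mathcal P_{d'}$, then $\{Q,Q'\}\in\mathcal P_{d+d'-2}$.*

*Proof.* Put $g_r=\sum_\xi\omega_\xi^r(|a_\xi|+|a_{-\xi}|)e^{i\xi\cdot x}$. The definition of $X_Q$ contains the factor $\omega_\xi^{-1}$, and by momentum conservation $\omega_\xi$ is at most a constant times the largest frequency of the other legs. Hence
$$\|X_Q(a)\|_{s'}\le C\|g_{s'-1}\,g_0^{d-2}\|_{L^2}\le C\|g_{s'-1}\|_{L^4}\|g_0\|_{L^{4(d-2)}}^{d-2}.$$
Sobolev embedding gives (2.1). The same argument bounds the associated multilinear map.

A coefficient of $\{Q,Q'\}$ is a sum over the finitely many ways of distributing the legs between $Q$ and $Q'$. In each, the contracted frequency $\xi$ is determined by momentum conservation and contributes the bounded factor $1/(2\omega_\xi)$. ∎

### 2.3. Removal of the detuned terms

The next proposition is the usual Birkhoff construction with a fixed cutoff on the divisors.

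**Proposition 2.2.** *Let $R\ge4$ be even and let $\gamma>0$. There is an analytic symplectic diffeomorphism $\Phi$ between neighborhoods of $0$ in $\mathfrak h^1$ with the following properties.*

1. *We have $H\circ\Phi=H_2+Z+\mathcal R$, where $Z=Z_4+Z_6+\dots+Z_R$ with $Z_d\in\mathcal P_d$, and every monomial of $Z$ has $|\Omega|<\gamma$. The term $Z_4$ consists of the monomials of $\frac\kappa4\int u^4$ with $|\Omega|<\gamma$. The remainder satisfies*
$$\|X_{\mathcal R}(b)\|_0\le C\|b\|_1^{R+1}.$$
2. *For each $s'\ge1$, both $\Phi$ and $\Phi^{-1}$ preserve membership in $\mathfrak h^{s'}$, and*
$$e^{-C_{s'}\|b\|_1^2}\|b\|_{s'}\le\|\Phi(b)\|_{s'}\le e^{C_{s'}\|b\|_1^2}\|b\|_{s'} .$$
3. *Both $\Phi$ and $\Phi^{-1}$ preserve the property of being supported in a given sublattice.*

*Proof.* Replacing $F$ by its Taylor polynomial of degree $R$ changes $dH$ by $O(\|a\|_1^{R+1})$. This bound survives composition with the maps below, so we may assume that $F$ is a polynomial.

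Suppose inductively that the Hamiltonian is analytic near $0\in\mathfrak h^1$, with Taylor series $H_2+Q_4+Q_6+\cdots$ and $Q_{d'}\in\mathcal P_{d'}$, and that the terms of degree less than $d$ have the required form. Write $Q_d=Z_d+Q_d'$, where $Q'_d$ collects the monomials with $|\Omega|\ge\gamma$. Multiply each monomial of $Q_d'$ by $i/\Omega$ to obtain $\chi\in\mathcal P_d$. Then $\{H_2,\chi\}=-Q_d'$.

By Lemma 2.1, the time-one flow of $X_\chi$ is analytic and symplectic near $0\in\mathfrak h^1$. Composing with it replaces the Taylor series of $H$ by
$$H+\{H,\chi\}+\tfrac12\{\{H,\chi\},\chi\}+\cdots .$$
The terms of degree less than $d$ are unchanged, and $Q_d$ becomes $Z_d$. The higher terms lie in the spaces $\mathcal P_{d'}$, again by Lemma 2.1.

Let $\Phi$ be the composition of these flows for $d=4,6,\dots,R$. The remainder is analytic and vanishes to order $R+2$, which gives (1). Property (2) follows from (2.1) and Grönwall's inequality. Property (3) follows from momentum conservation. ∎

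If $a(t)$ is a small smooth solution, then $b=\Phi^{-1}(a)$ belongs to $C^1(\mathbb R;\mathfrak h^1)$. Since $\Phi$ is symplectic,
$$\dot b=X_{H_2}(b)+X_Z(b)+X_{\mathcal R}(b).\tag{2.2}$$

## 3. The frequencies

### 3.1. Parameters

Fix $s>2$ and $K>1$. Choose an integer $n\geq1$ such that
$$(n+4)^{s-1/2}\ge4K\big(4^{2s-1}+10n^2\big)^{1/2}.\tag{3.1}$$
Choose $0<\theta<\min(s-2,\frac18)$ so small that
$$\frac{1+s+\theta}{1/4-2\theta}\le4s+5,\tag{3.2}$$
and an even integer $R\ge6s/\theta$.

The variable parameters are a large number $N\in p_2\mathbb N$ and a number $\varepsilon$ with
$$N^{2\theta-1/4}\le\varepsilon\le1.\tag{3.3}$$
We put
$$\delta=\varepsilon N^{-\theta},\qquad\rho=\varepsilon N^{-s},\qquad h=N^2\rho/\delta=N^{2-s+\theta}.$$
Here $\delta$ will be the amplitude of the background, and $\rho$ that of the pumps and the carrier. As $N\to\infty$,
$$\delta\to0,\qquad h\to0,\qquad N^{-1/2}=o(\delta^2),\qquad \rho\le\delta/N,\qquad\delta^{R+1}\le\rho^6 .\tag{3.4}$$
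From now on, constants in $O(\cdot)$ and $\lesssim$ are independent of $N$ and $\varepsilon$. The notation $o(1)$ refers to $N\to\infty$, uniformly in $\varepsilon$ subject to (3.3).

We work on the sublattice
$$\Gamma=\{\xi\in L^*:\ \xi=(j,Nk)\text{ with }k\in\mathbb Z\}.$$
In each sector, $j$ runs through a translate of $\mathbb Z$. Sector $0$ is $\mathbb Z\times\{0\}$, which we identify with $\mathbb Z$.

### 3.2. The background

Given $S=\{\zeta_1,\dots,\zeta_n\}\subset\mathbb Z$ and $\ell\in\mathbb Z^n$, write
$$\ell\cdot\zeta=\sum\ell_i\zeta_i,\qquad\ell\cdot\omega=\sum\ell_i\omega_{\zeta_i},\qquad|\ell|=\sum|\ell_i|.$$

**Lemma 3.1.** *For every $R'\in\mathbb N$ there are integers $0<\zeta_1<\dots<\zeta_n$ such that, whenever $|\ell|\le R'$ and $j,j'\in\mathbb Z$:*

- *(a) if $\ell\cdot\zeta=0$, then $\ell=0$;*
- *(b) if $(\ell\cdot\zeta,\ell\cdot\omega)=(j,\omega_j)$, then $j\in S$;*
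- *(c) if $(\ell\cdot\zeta,\ell\cdot\omega)=(j+j',\omega_j+\omega_{j'})$, then $j\in S$ or $j'\in S$.*

*Proof.* Put $z(j)=\omega_j+j>0$, so that $\omega_j-j=m^2/z(j)$. The function $z$ is increasing, its values have no accumulation point in $(0,\infty)$, and $z(j)=2j+o(1)$ as $j\to+\infty$. Let $z_i=z(\zeta_i)$. We use induction on $n$, starting from the empty set, and prove in addition:

- (d) if $0<|\ell|\le R'$, then $\sum\ell_i/z_i\ne0$.

For $p\ge2$, let $\varphi_p=\frac12(p+\sqrt{p^2-4})$. This number is irrational for $p\ge3$. By equidistribution, infinitely many positive integers $\zeta$ satisfy
$$\operatorname{dist}(\varphi_p\zeta,\mathbb Z)\ge\frac1{4R'}\qquad(3\le p\le R').\tag{3.5}$$
We claim that every sufficiently large such integer can serve as $\zeta_n$.

It suffices to treat a fixed $\ell=(\ell',p)$ with $p\ne0$, along a sequence $\zeta_n\to\infty$. Put $A=\sum_{i<n}\ell_iz_i$ and $B=\sum_{i<n}\ell_i/z_i$. By the inductive hypothesis, $B=0$ only if $\ell'=0$. Properties (a) and (d) clearly hold for large $\zeta_n$.

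The hypothesis of (b) says that $z(j)=A+pz_n$ and $1/z(j)=B+p/z_n$. Thus $(A+pz_n)(B+p/z_n)=1$. For large $z_n$ this forces $B=0$, hence $\ell'=0$ and $p^2=1$. Since $z(j)>0$, we get $p=1$ and $j=\zeta_n$.

For (c), put $z=z(j)$ and $z'=z(j')$, with $z\ge z'$. The hypothesis says that
$$z+z'=A+pz_n,\qquad\frac1z+\frac1{z'}=B+\frac p{z_n}.$$
Hence $p>0$ and $z\to\infty$. There are two cases.

- Suppose $B\ne0$. Then $1/z'\to B$, so by discreteness $1/z'=B$ eventually. Therefore $z=z_n/p$, and the first equation forces $p=1$. Thus $j=\zeta_n$.
- Suppose $B=0$. Then $A=0$, $z+z'=pz_n$ and $zz'=z_n^2$. Hence $p\ge2$ and $z=\varphi_pz_n$. If $p=2$, then $j=\zeta_n$. If $p\ge3$, then $j-\varphi_p\zeta_n\to0$, contrary to (3.5). ∎

We fix $S$ by applying the lemma with $R'=(2n+7)(R+1)$.

### 3.3. The conjugated dispersion relation

For $\beta\in(0,1)$, put $\lambda=(1-\beta^2)^{-1/2}$. For $\xi=(j,Nk)\in\Gamma$, define
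$$E(\xi)=\omega_\xi-\beta j-\frac{Nk}\lambda,\qquad q(\xi)=\frac{j-\beta\lambda Nk}{(2\lambda^3N)^{1/2}} .$$
Passing from $\omega$ to $E$ amounts to conjugating away the rest-energy oscillation in a frame moving with velocity $\beta$. The function $q$ is the laboratory frequency. Since $(\beta,1/\lambda)$ is a unit vector, $E>0$. Since $\omega-E$ is linear in $\xi$, the detuning of any monomial equals $\sum\sigma_lE(\xi_l)$.

**Lemma 3.2.** *If $k<0$, then $E(\xi)\ge N/\lambda$. If $k=0$, then $E(\xi)\ge(1-\beta)|j|$. If $k\ge1$, and $k$ and $q$ remain bounded, then*
$$\omega_\xi=\lambda Nk+O(N^{1/2}),\qquad E(\xi)=\frac{q^2}{k}+O(N^{-1/2}).$$

*Proof.* The first two claims follow from $\omega_\xi\ge|j|$. For the third, write $\omega_\xi=Nk\,\psi(j/Nk)+O(N^{-1})$ with $\psi(y)=\sqrt{1+y^2}$. Expand at $y=\beta\lambda$, where $\psi=\lambda$, $\psi'=\beta$ and $\psi''=\lambda^{-3}$. ∎

For $k\ge1$ we call $V=q/k$ the *velocity* of $\xi$. We will use the identities
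$$\frac{q^2}k+\frac{q'^2}{k'}-\frac{(q+q')^2}{k+k'}=\frac{kk'}{k+k'}(V-V')^2=:D_+,\tag{3.6}$$
$$\frac{q'^2}{k'}+\frac{(q-q')^2}{k-k'}-\frac{q^2}k=\frac{kk'}{k-k'}(V-V')^2=:D_-\qquad(k>k').\tag{3.7}$$

Let $\mu_i=E(\zeta_i)=\omega_{\zeta_i}-\beta\zeta_i$ and $\ell\cdot\mu=\sum\ell_i\mu_i$. Put $k_i=i+4$ for $0\le i\le n$, and $V_0=0$. For $1\le i\le n$, put
$$\varsigma_i=\Big(\frac{k_i\mu_i}{k_{i-1}}\Big)^{1/2},\qquad U_i=V_{i-1}+\varsigma_i,\qquad V_i=V_{i-1}+\frac{\varsigma_i}{k_i}.$$
The pairs $\mathsf c_i=(k_i,V_i)$ and $\mathsf p_i=(1,U_i)$ will be the limiting sectors and velocities of the carrier modes and the pumps. We call them *labels*.

**Lemma 3.3.** *There is $\beta\in(0,1)$ such that, for all $|\ell|\le R$:*

- *(a) $\ell\cdot\mu\ne0$ if $\ell\ne0$;*
- *(b) $\ell\cdot\mu\ne E(j)$ if $j\in\mathbb Z\setminus S$;*
- *(c) for any two distinct labels, $\ell\cdot\mu\ne D_+$, and $\ell\cdot\mu\neq D_-$ whenever $D_-$ is defined. The only exceptions have $\ell=e_i$, and are $D_+$ for $\{\mathsf c_{i-1},\mathsf p_i\}$ and $D_-$ for $(\mathsf c_i,\mathsf p_i)$ and $(\mathsf c_i,\mathsf c_{i-1})$.*

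*Proof.* These are countably many conditions, each asking that a real-analytic function of $\beta$ not vanish. It is enough to show that none of these functions vanishes identically. For (a) and (b), this is Lemma 3.1(a) and (b).

In (c), we have $V-V'=\sum t_i\sqrt{\mu_i}$, with $t_i$ independent of $\beta$. The definitions show that at least two of the $t_i$ are nonzero, unless both labels belong to one triple $\{\mathsf c_{i-1},\mathsf p_i,\mathsf c_i\}$.

Suppose that two are nonzero and that $(V-V')^2$ is affine in $\beta$. The zeros $\omega_{\zeta_i}/\zeta_i$ of the functions $\mu_i$ are distinct. Continuing analytically around the zero of $\mu_i$, where $t_i\ne0$, changes the sign of $\sqrt{\mu_i}$ only. Hence $\sum_{l\ne i}t_l\sqrt{\mu_l}\equiv0$. Continuing around the other zeros gives $t_l=0$ for all $l\ne i$, a contradiction.

Within a triple, $D_\pm=r\mu_i$, where $r$ is given by the following table with $k=k_{i-1}$.

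| pair | $r$ for $D_+$ | $r$ for $D_-$ |
|---|---|---|
| $(\mathsf c_{i-1},\mathsf p_i)$ | $1$ | $(k+1)/(k-1)$ |
| $(\mathsf c_i,\mathsf p_i)$ | $k/(k+2)$ | $1$ |
| $(\mathsf c_i,\mathsf c_{i-1})$ | $1/(2k+1)$ | $1$ |

If $r\mu_i\equiv\ell\cdot\mu$, then $r\zeta_i=\ell\cdot\zeta$. Clearing the denominator and using Lemma 3.1(a) gives $\ell=re_i$, so $r$ is an integer. Since $k\ge4$, this leaves only the entries equal to $1$. ∎

Fix such a $\beta$. Consider the absolute differences between the two sides of the inequalities in Lemma 3.3, together with the numbers
$$|\omega_j+\omega_{j'}-\ell\cdot\omega|,\qquad j,j'\in\mathbb Z\setminus S,\quad j+j'=\ell\cdot\zeta,\quad|\ell|\le R.\tag{3.8}$$
All of these are positive, and only finitely many are less than $1$. Fix $\gamma\in(0,1)$ such that $2\gamma$ is smaller than all of them, and apply Proposition 2.2 with this $R$ and $\gamma$. None of the choices made so far involves $N$ or $\varepsilon$.

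### 3.4. The active modes

Define
$$J_i=\sqrt{i(n+1-i)},\qquad\alpha_i=\frac{k_{i-1}k_iJ_i^2}{10n},\qquad\mathsf M_{il}=\frac{3\kappa}{2\omega_{\zeta_i}}\begin{cases}1,&l=i,\\2,&l\ne i.\end{cases}$$
The matrix $\mathsf M$ is invertible, since it is an invertible diagonal matrix times a matrix with eigenvalues $2n-1$ and $-1$.

**Lemma 3.4.** *For large $N$ there are $\xi_0,\dots,\xi_n,\eta_1,\dots,\eta_n\in\Gamma$ such that:*

- *$\xi_i$ lies in sector $k_i$ and has velocity $V_i+o(1)$;*
- *$\eta_i$ lies in sector $1$ and has velocity $U_i+o(1)$;*
- *$\xi_{i-1}+\eta_i=\xi_i+\zeta_i$, and*
$$\Delta_i:=\omega_{\xi_{i-1}}+\omega_{\eta_i}-\omega_{\xi_i}-\omega_{\zeta_i}=\delta^2(\mathsf M\alpha)_i+O(N^{-1/2}).\tag{3.9}$$

*Proof.* In each positive sector the velocities form an arithmetic progression of step $O(N^{-1/2})$. Choose $\xi_0$ in sector $4$ with velocity $O(N^{-1/2})$. Given $\xi_{i-1}$, choose $\eta_i$ in sector $1$ with
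$$V(\eta_i)=V(\xi_{i-1})+\Big(\frac{k_i}{k_{i-1}}\big(\mu_i+\delta^2(\mathsf M\alpha)_i\big)\Big)^{1/2}+O(N^{-1/2}),$$
and set $\xi_i=\xi_{i-1}+\eta_i-\zeta_i$. The function $q$ is linear and $q(\zeta_i)=O(N^{-1/2})$, so the velocities have the stated limits. Formula (3.9) follows from Lemma 3.2 and (3.6). ∎

Let $\Lambda$ be the set of these $2n+1$ *active* modes. They are distinct for large $N$, by Lemma 3.3(c) with $\ell=0$. We call the modes of $\Gamma\setminus(S\cup\Lambda)$ *residual*.

### 3.5. Computation of the resonant terms

Restrict $Z$ to sequences supported in $\Gamma$. Let $Z^{p,r}$ be the sum of its monomials having $p$ active legs, $r$ residual legs, and any number of background legs. Put $I_i=|b_{\zeta_i}|^2$.

**Proposition 3.5.** *For large $N$:*

1. *$Z^{1,0}=Z^{0,1}=Z^{1,1}=Z^{2,1}=0$.*
2. *In each monomial of $Z^{0,2}$, the two residual legs have opposite signs.*
3. *In each monomial of $Z^{1,2}$, neither residual leg lies in sector $0$.*
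4. *We have*
$$Z^{0,0}=\mathcal H(I),\qquad Z^{2,0}=\sum_{\xi\in\Lambda}W_\xi(I)|b_\xi|^2,\qquad Z^{3,0}=2\operatorname{Re}\sum_{i=1}^nG_i(I)\,b_{\xi_{i-1}}b_{\eta_i}\bar b_{\xi_i}\bar b_{\zeta_i}.$$
*Here $\mathcal H,W_\xi,G_i$ are polynomials whose degrees and coefficients are bounded uniformly in $N$. The polynomials $\mathcal H$ and $W_\xi$ are real, and*
$$\mathcal H(I)=\frac{3\kappa}2\Big(2\Big(\sum I_i\Big)^2-\sum I_i^2\Big)+O(|I|^3),\qquad W_\xi(0)=0,\qquad G_i(0)=6\kappa .$$

*Proof.* Take a monomial of $Z$, and let $-\ell_i$ be the sum of the signs of its legs at $\zeta_i$. The legs outside $S$ satisfy
$$\sum\sigma\xi=(\ell\cdot\zeta,0),\qquad\Big|\sum\sigma E(\xi)-\ell\cdot\mu\Big|<\gamma .\tag{3.10}$$
Moreover $|\ell|\le R$, and $|\ell|\equiv p+r\pmod2$ because the degree is even. We may reverse all the signs when convenient.

Suppose that all the legs outside $S$ have the same sign. Then each has bounded $E$, so none lies in a negative sector. Their sectors sum to zero, so all of them lie in sector $0$. We now distinguish cases according to the number of legs outside $S$.

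*No leg.* Lemma 3.1(a) gives $\ell=0$, so the monomial is a function of $I$.

*One leg.* It lies in sector $0$, and (3.10) contradicts Lemma 3.3(b) and the choice of $\gamma$.

*Two legs.* If the signs agree, both legs lie in sector $0$, which is excluded by (3.8). This proves (2). If the signs differ and one leg is active, then the two frequencies lie in the same sector at bounded distance. By Lemma 3.2 their values of $E$ differ by $o(1)$. Hence $|\ell\cdot\mu|<2\gamma$, so $\ell=0$ and the two frequencies coincide. This gives $Z^{1,1}=0$ and the form of $Z^{2,0}$.

*Three legs, at least one of them active.* The signs cannot all agree. We may therefore name the frequencies so that
$$\xi+\xi'=\xi''+(\ell\cdot\zeta,0),\qquad|E(\xi)+E(\xi')-E(\xi'')-\ell\cdot\mu|<\gamma .\tag{3.11}$$
Since $0\le\omega_\xi-|\xi|\le m$, it follows that
$$|\xi|+|\xi'|-|\xi+\xi'|=O(1).\tag{3.12}$$

We first show that none of the three lies in sector $0$. Suppose that $\xi''$ does. Then $\xi$ or $\xi'$ is active, and its length exceeds the modulus of its first component by an amount $\gtrsim N$. Since $\xi+\xi'$ has second component zero, this contradicts (3.12).

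Suppose instead that $\xi'=(j,0)$, so that $j\notin S$. We claim that $j$ is bounded.

- If $\xi''$ is active, (3.11) bounds $E(j)$, and hence $j$.
- If $\xi$ is active, the angle $\vartheta$ between $\xi$ and $(j,0)$ is bounded away from zero. The elementary inequality
$$|\xi|+|\xi'|-|\xi+\xi'|\ge\tfrac12(1-\cos\vartheta)\min(|\xi|,|\xi'|)$$
and (3.12) again bound $j$.

In both cases $\xi$ and $\xi''$ lie in the same sector at bounded distance, so $E(\xi)-E(\xi'')=o(1)$. Thus $|E(j)-\ell\cdot\mu|<2\gamma$, which is impossible. The case in which $\xi$ lies in sector $0$ is symmetric. This proves (3).

Now assume that at least two of the three legs are active.

- Suppose that $\xi$ and $\xi'$ are active. Lemma 3.2 and (3.6) give $|D_+-\ell\cdot\mu|<2\gamma$, where $D_+$ is computed from their labels. If $\xi=\xi'$, this forces $\ell=0$, although $|\ell|$ is odd. Otherwise Lemma 3.3(c) gives $\{\xi,\xi'\}=\{\xi_{i-1},\eta_i\}$ and $\ell=e_i$. Then $\xi''=\xi_i$.
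- Suppose that $\xi''$ and, say, $\xi'$ are active. Then $E(\xi)$ is bounded, so $\xi$ lies in a positive sector. Lemma 3.2 and (3.7) give $|D_--\ell\cdot\mu|<2\gamma$ for the labels of $\xi''$ and $\xi'$. Hence $\xi''=\xi_i$, $\xi'\in\{\eta_i,\xi_{i-1}\}$ and $\ell=e_i$. By (3.11), $\xi$ is the remaining member of the triple.

This gives $Z^{2,1}=0$ and the form of $Z^{3,0}$.

The coefficient bounds hold because $Z$ does not depend on $N$. The leading terms are read off from $\frac\kappa4\int u^4$. In particular, the monomial $b_{\xi_{i-1}}b_{\eta_i}\bar b_{\xi_i}\bar b_{\zeta_i}$ has coefficient $4!\,\kappa/4=6\kappa$ there, and it belongs to $Z_4$ because $\Delta_i=o(1)$. ∎

### 3.6. Exact resonance

Define the nonlinear frequencies
$$\nu_{\zeta_i}(I)=\omega_{\zeta_i}+\frac{\partial_i\mathcal H(I)}{2\omega_{\zeta_i}},\qquad\nu_\xi(I)=\omega_\xi+\frac{W_\xi(I)}{2\omega_\xi}\quad(\xi\in\Lambda).$$

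**Lemma 3.6.** *For large $N$ there is $I^*=\delta^2(\alpha+o(1))\in(0,\infty)^n$ such that the numbers $\nu^*_\xi=\nu_\xi(I^*)$ satisfy*
$$\nu^*_{\xi_{i-1}}+\nu^*_{\eta_i}=\nu^*_{\xi_i}+\nu^*_{\zeta_i}\qquad(1\le i\le n).\tag{3.13}$$

*Proof.* By Proposition 3.5(4), the equations have the form $\mathsf MI=\Delta+\mathsf N(I)$, where $\mathsf N(0)=0$ and $|d\mathsf N(I)|\lesssim|I|+N^{-1}$. By (3.4) and (3.9), $\mathsf M^{-1}\Delta=\delta^2(\alpha+o(1))$. The map $I\mapsto\mathsf M^{-1}(\Delta+\mathsf N(I))$ is therefore a contraction of the ball $|I|\le2|\alpha|\delta^2$, and its fixed point has the stated form. ∎

## 4. Dynamics at the laboratory scale

In §5 the normalized carrier amplitudes $v_0,\dots,v_n$ and pump amplitudes $w_1,\dots,w_n$ will converge to the solution of
$$\frac{dv_i}{d\tau}=g_iv_{i-1}w_i-g_{i+1}v_{i+1}\bar w_{i+1},\qquad\frac{dw_i}{d\tau}=-g_i\bar v_{i-1}v_i,\qquad g_i=\frac{J_i}{\sqrt{10n}},\tag{4.1}$$
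with initial data
$$v(0)=(1,0,\dots,0),\qquad w_i(0)=\sqrt{10n}.\tag{4.2}$$
Terms containing $g_0=g_{n+1}=0$ are omitted.

**Proposition 4.1.** *The solution of (4.1)–(4.2) is global and real. It satisfies $|v|=1$, $0<w_i\le\sqrt{10n}$, and*
$$v_n(\pi/2)>2/3 .$$

*Proof.* The equations and the data are real. Differentiation shows that $\sum_lv_l^2$ and each $w_i^2+\sum_{l\ge i}v_l^2$ are conserved. Hence the solution is global and $10n-1\le w_i^2\le10n$. Since $J_i\le n$,
$$|g_iw_i-J_i|\le\frac{J_i}{10n}\le\frac1{10}.$$
Thus $dv/d\tau=\mathsf Jv+\mathsf E(\tau)v$, where $(\mathsf Jv)_i=J_iv_{i-1}-J_{i+1}v_{i+1}$ and $\|\mathsf E\|\le1/5$.

The matrix $\mathsf J$ is antisymmetric, and one checks directly that
$$\big(e^{\tau\mathsf J}v(0)\big)_i=\binom ni^{1/2}\cos^{n-i}\tau\,\sin^i\tau .$$
At $\tau=\pi/2$ this vector is $(0,\dots,0,1)$. By Duhamel's formula, $v(\pi/2)$ lies within $\pi/10<1/3$ of it. ∎

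## 5. Uniform estimates

We now follow a true solution up to the time
$$T=\frac{\pi\lambda N}{6\delta\rho}=\frac{\pi\lambda}6\,\varepsilon^{-2}N^{1+s+\theta}.\tag{5.1}$$
The slow time is $\tau=3\delta\rho t/(\lambda N)$, so $t=T$ corresponds to $\tau=\pi/2$. We estimate first the residual modes, then the background, and finally the active modes. The small factor $h$ closes the argument.

Let $b(0)$ have the nonzero components
$$b_{\zeta_i}(0)=-i\kappa\sqrt{I_i^*},\qquad b_{\xi_0}(0)=\rho k_0^{-1/2},\qquad b_{\eta_i}(0)=\rho\sqrt{10n},$$
where the factor $i$ in $-i\kappa$ is the imaginary unit. Then $\|b(0)\|_1\lesssim\delta+N\rho\lesssim\delta$. By Proposition 2.2, $a(0)=\Phi(b(0))$ is smooth, supported in $\Gamma$, and of size $O(\delta)$ in $\mathfrak h^1$.

Let $a(t)$ be the corresponding global solution, and put $b(t)=\Phi^{-1}(a(t))$. For all $t$, the sequence $b(t)$ is supported in $\Gamma$, solves (2.2), and satisfies
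$$\|b(t)\|_1\lesssim\delta,\qquad\|X_{\mathcal R}(b(t))\|_0\lesssim\delta^{R+1}\le\rho^6 .\tag{5.2}$$

Define $\phi_i,v_i,w_i$ by
$$b_{\zeta_i}=b_{\zeta_i}(0)\,e^{-i\nu^*_{\zeta_i}t}\phi_i,\qquad b_{\xi_i}=\rho k_i^{-1/2}e^{-i\nu^*_{\xi_i}t}v_i,\qquad b_{\eta_i}=\rho\,e^{-i\nu^*_{\eta_i}t}w_i .\tag{5.3}$$
Let
$$\mathcal A=2\sum_{\xi\text{ residual}}\omega_\xi|b_\xi|^2$$
be the total action of the residual modes. In §§5.1–5.4 we assume that, on an interval $[0,t_*]\subset[0,T]$,
$$|v_i|,|w_i|\le2\sqrt{10n},\qquad\mathcal A\le\rho^2/N^2 .\tag{5.4}$$
These inequalities hold strictly at $t=0$. The constants below do not depend on $t_*$.

### 5.1. Multilinear estimates

**Lemma 5.1.** *Put $Z'=Z-Z^{0,0}-Z^{2,0}-Z^{3,0}$. On $[0,t_*]$,*
$$|\{\mathcal A,Z\}|\lesssim\rho^3\mathcal A^{1/2}+\frac{\delta\rho}N\,\mathcal A,\tag{5.5}$$
$$\Big|\frac{\partial Z'}{\partial\bar b_\xi}\Big|\lesssim\rho^3+\delta\mathcal A\qquad(\xi\in S\cup\Lambda).\tag{5.6}$$

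*Proof.* Each background leg is $O(\delta)$ and each active leg is $O(\rho)$. There are boundedly many choices for these legs. Once they are fixed, the signed sum of the $r$ residual frequencies is fixed as well. The sum over the residual legs is then $O(\|g\|_{L^r}^r)$, where
$$g=\sum_{\xi\text{ residual}}|b_\xi|e^{i\xi\cdot x}.$$
For $r\le4$, the embedding $H^{1/2}(\mathbb T)\subset L^4(\mathbb T)$ bounds this by $\mathcal A^{r/2}$. For $r>4$, Sobolev embedding and interpolation give
$$\|g\|_{L^r}^r\lesssim\|g\|_{H^{1/2}}^4\|g\|_{H^1}^{r-4}\lesssim\mathcal A^2 .$$

The flow of $\mathcal A$ rotates all residual modes by the same phase. Taking the bracket with $\mathcal A$ therefore multiplies a monomial, up to a factor of modulus one, by the sum of the signs of its residual legs. So the terms with $r=0$ do not contribute, and by Proposition 3.5(2) neither does $Z^{0,2}$. Using Proposition 3.5(1) and the fact that every monomial has at least four legs, we bound the other terms as follows.

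| terms | bound |
|---|---|
| $r=1$, $p\ge3$ | $\rho^3\mathcal A^{1/2}$ |
| $r=2$, $p=1$ | $\delta\rho\,\mathcal A/N$ |
| $r=2$, $p\ge2$ | $\rho^2\mathcal A$ |
| $r=3$ | $\delta\mathcal A^{3/2}$ |
| $r\ge4$ | $\mathcal A^2$ |

The factor $1/N$ in the second row comes from Proposition 3.5(3). Both residual legs there have $\omega\ge N$, so Cauchy–Schwarz bounds their contribution by $\mathcal A/N$. The last three rows are $O(\delta\rho\mathcal A/N)$, by (3.4) and (5.4). This proves (5.5).

A monomial of $Z'$ has $r=0$ and $p\ge4$, or $r=1$ and $p\ge3$, or $r\ge2$. In the first two cases, differentiation leaves at least three active or residual legs, giving $O(\rho^3)$. In the last case it leaves two residual legs and at least one further leg, giving $O(\delta\mathcal A)$. This proves (5.6). ∎

### 5.2. The residual modes

**Proposition 5.2.** *On $[0,t_*]$, we have $\mathcal A\lesssim h^2\rho^2/N^2$.*

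*Proof.* We have $\{\mathcal A,H_2\}=0$, and $|d\mathcal A(X_{\mathcal R})|\lesssim\|b\|_1\|X_{\mathcal R}\|_0\lesssim\rho^6$. By (5.1) and (5.5),
$$|\dot{\mathcal A}|\lesssim\rho^3\mathcal A^{1/2}+T^{-1}\mathcal A+\rho^6\lesssim T^{-1}\mathcal A+T\rho^6 .$$
Since $\mathcal A(0)=0$ and $t_*\le T$, Grönwall's inequality gives
$$\mathcal A\lesssim T^2\rho^6\lesssim\frac{N^2\rho^4}{\delta^2}=\frac{h^2\rho^2}{N^2}.\qquad∎$$

### 5.3. The background

**Proposition 5.3.** *On $[0,t_*]$, we have $T|I-I^*|\lesssim h$ and $\phi_i=1+O(h)$.*

*Proof.* By Proposition 3.5(4), (5.2) and (5.6),
$$\dot b_{\zeta_i}=-i\big(\nu_{\zeta_i}(I)+r_i\big)b_{\zeta_i}+O(\rho^3+\delta\mathcal A).\tag{5.7}$$
Here $r_i=O(\rho^2)$ comes from $Z^{2,0}$ and is real. Hence $|\dot I|\lesssim\delta\rho^3+\delta^2\mathcal A$. Since $I(0)=I^*$, Proposition 5.2 gives
$$T|I-I^*|\lesssim T^2\delta\rho^3+T^2\delta^2\mathcal A\lesssim h+h^2 .$$
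Returning to (5.7), and using $|b_{\zeta_i}(0)|\gtrsim\delta$, we find
$$|\dot\phi_i|\lesssim|I-I^*|+\rho^2+\rho^3/\delta+\mathcal A\lesssim|I-I^*|+\rho^2 .$$
Finally, $T\rho^2\lesssim N\rho/\delta\le h$, so integration gives the claim. ∎

### 5.4. The active modes

**Proposition 5.4.** *On $[0,t_*]$, the functions $(v,w)$ of (5.3) differ by $o(1)$ from the solution of (4.1)–(4.2).*

*Proof.* For $\xi\in\Lambda$, equations (2.2), (5.2) and (5.6) give
$$\dot b_\xi=-i\nu_\xi(I)b_\xi-\frac i{2\omega_\xi}\frac{\partial Z^{3,0}}{\partial\bar b_\xi}+O\Big(\frac{\rho^3+\delta\mathcal A}N+\rho^6\Big).$$
Passing to the variables (5.3) and the time $\tau$ multiplies the error by $O(T/\rho)$. It becomes
$$O\Big(\frac\rho\delta+\frac{\mathcal A}{\rho^2}+\frac{N\rho^4}\delta\Big)=o(1).$$
The difference $\nu_\xi(I)-\nu_\xi^*$ contributes $O(T|I-I^*|)=o(1)$, by Proposition 5.3.

In the terms coming from $Z^{3,0}$, the oscillating factors cancel exactly, by (3.13). In addition,
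$$G_i(I)=6\kappa+o(1),\qquad\sqrt{I_i^*}=\delta\big(\sqrt{\alpha_i}+o(1)\big),\qquad\phi_i=1+o(1),$$
and $\omega_\xi=\lambda Nk(1+o(1))$ for an active mode in sector $k$. For example, the monomial $b_{\xi_{i-1}}b_{\eta_i}\bar b_{\xi_i}\bar b_{\zeta_i}$ contributes to $dv_i/dt$ the term
$$\frac{3\delta\rho}{\lambda N}\bigg(\Big(\frac{\alpha_i}{k_{i-1}k_i}\Big)^{1/2}v_{i-1}w_i+o(1)\bigg)=\frac{d\tau}{dt}\big(g_iv_{i-1}w_i+o(1)\big).$$
In the same way, its conjugate contributes $-g_iv_i\bar w_i+o(1)$ to $dv_{i-1}/d\tau$, and $-g_i\bar v_{i-1}v_i+o(1)$ to $dw_i/d\tau$.

Thus $(v,w)$ solves (4.1) with an error $o(1)$, and it has the data (4.2). The right side of (4.1) is Lipschitz on the set (5.4), and $\tau\le\pi/2$. Grönwall's inequality completes the proof. ∎

### 5.5. Combining the estimates

*Proof of Theorem 1.1.* For large $N$, Propositions 4.1, 5.2 and 5.4 show that (5.4) holds with strict inequalities on $[0,t_*]$. By continuity, (5.4) holds on all of $[0,T]$. In particular, $|v_n|\ge2/3-o(1)$ at $t=T$.

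Put $B_0=\lambda^s(4^{2s-1}+10n^2)^{1/2}$. The background contributes $O(\delta^2)=o(\varepsilon^2)$ to $\|b(0)\|_s^2$. Hence
$$\|b(0)\|_s=\big(B_0+o(1)\big)\varepsilon,\qquad\|b(T)\|_s\ge\omega_{\xi_n}^s|b_{\xi_n}(T)|\ge\big(\tfrac23-o(1)\big)\lambda^s(n+4)^{s-1/2}\varepsilon .$$
By (5.2) and Proposition 2.2(2), we have $\|a(t)\|_s=(1+o(1))\|b(t)\|_s$. Together with (3.1), this shows that there is $N_0$ such that
$$\|a(0)\|_s\le2B_0\varepsilon,\qquad\|a(T)\|_s\ge\tfrac12\lambda^s(n+4)^{s-1/2}\varepsilon\ge K\cdot2B_0\varepsilon$$
whenever $N\ge N_0$ and (3.3) holds.

Now let $\varepsilon'\in(0,1]$ be the size prescribed in the theorem. Set $\varepsilon=\varepsilon'/(2B_0)\le1$, and let $N$ be the least element of $p_2\mathbb N$ with
$$N\ge\max\big(N_0,\ \varepsilon^{-1/(1/4-2\theta)}\big).$$
Then (3.3) holds, $\|a(0)\|_s\le\varepsilon'$, and $\|a(T)\|_s\ge K\varepsilon'$. By (5.1) and (3.2),
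$$T\lesssim\varepsilon^{-2}N^{1+s+\theta}\lesssim(\varepsilon')^{-4s-7}.\qquad∎$$

## Appendix A. Index of notation

Frequencies:

- $N$ is the transverse spacing and $\Gamma$ the corresponding sublattice; see §3.1.
- $S=\{\zeta_i\}$ is the background, and $\Lambda=\{\xi_i,\eta_i\}$ is the set of active modes; see §§3.2 and 3.4.
- $E$, $q$, $V$ are the conjugated energy, the laboratory frequency and the velocity, and $\mu_i=E(\zeta_i)$; see §3.3.

Sizes:

- $\delta=\varepsilon N^{-\theta}$ and $\rho=\varepsilon N^{-s}$ are the background and active amplitudes.
- $h=N^2\rho/\delta$ measures the reaction on the background.
- $\mathcal A$ is the action of the residual modes.

Hamiltonians:

- $\Phi$, $Z$, $\mathcal R$ are the normalizing map, the normal form and the remainder.
- $Z^{p,r}$ is the part of $Z$ with $p$ active and $r$ residual legs.

## Appendix B. Why not just use exact resonances?

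On $\mathbb R^2/2\pi\mathbb Z^2$ with $m^2$ transcendental, the numbers $\sqrt{p+m^2}$, $p=0,1,2,\dots$, are linearly independent over $\mathbb Q$. Every monomial with $\Omega=0$ then commutes with every Sobolev norm. A construction based on the exactly resonant part of the Hamiltonian, as in [CKSTT10], therefore produces no growth at any order. The relations (3.13) avoid this obstruction because they involve the nonlinear frequencies.

The need for tuning also accounts for the hypothesis $s>2$. Each step of the carrier deposits an action of order $N\rho^2$ in the background and shifts its frequencies by a comparable amount. The resonance survives if this shift is small compared with the interaction rate $\delta\rho/N$. The ratio of the two is $h$.

Finally, the moving frame is needed for Proposition 3.5(3). If $\beta=0$, then $E(-\zeta_i)=E(\zeta_i)$. The active modes can then couple to the residual mode $-\zeta_i$, and the factor $1/N$ in (5.5) is lost.
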